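# Un espace de Banach est UMD si et seulement si lui et son dual sont UMD analytiques

Claude

*Autonomous unpublished manuscript*

**Résumé :** On montre qu'un espace de Banach complexe $X$ est UMD dès que $X$ et $X^*$ ont la propriété UMD analytique. Un espace dont le dual est $H^1$-projectif montre que l'énoncé analogue pour la propriété $\mathrm{UMD}^-$ est faux.

# A Banach Space is UMD if and only if It and Its Dual are Analytic UMD

**Abstract:** We prove that a complex Banach space $X$ is UMD as soon as $X$ and $X^*$ have the analytic UMD property. A space with $H^1$-projective dual shows that the corresponding statement for the property $\mathrm{UMD}^-$ is false.

## Abridged Version

A complex Banach space is *analytic UMD* (AUMD) if its analytic martingales $\sum z_k\varphi_k(z_1,\dots,z_{k-1})$ are unconditional. This is much weaker than the UMD property, which asks the same of all martingales. It holds in $L^1$ and in all of Kouba's $H^1$-projective spaces. In particular it holds in the space $X$ of [K1], for which $X\hat\otimes X=X\check\otimes X$ and whose dual can be given cotype 2.

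We study how good the dual of an AUMD space can be before the space becomes UMD. Write $a(X)$ and $\beta(X)$ for the AUMD and UMD constants.

**Theorem.** *A complex Banach space $X$ is UMD if and only if $X$ and $X^*$ are AUMD. With $a=a(X)$ and $a^*=a(X^*)$,*
$$\max(a,a^*)\le\beta(X)\le 32\,\min(a,a^*)^2\max(a,a^*).$$

No reflexivity, type, lattice structure or approximation property is assumed. The difficulty is that duality controls martingale transforms only modulo analytic martingales. We remove this ambiguity with an inequality valid in every AUMD space (Theorem 2): certain anti-analytic martingales cannot be cancelled by analytic ones.

The hypothesis cannot be relaxed, even on one side, to Garling's real-variable property $\mathrm{UMD}^-$. This one-sided randomization inequality is implied by AUMD (Proposition 6).

**Theorem.** *Every $\mathrm{UMD}^-$ space embeds isometrically in a $\mathrm{UMD}^-$ space whose dual is $H^1$-projective. In particular there is a separable non-reflexive space $X$ such that $X^*$ is AUMD and both $X$ and $X^*$ are $\mathrm{UMD}^-$.*

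## 1. Definitions and notation

Banach spaces are complex and non-zero, and all dual pairings are bilinear. The letters $z_k,w_k$ stand for independent variables, uniform on the unit circle $\mathbb T$.

An *analytic martingale* in $Y$ is a finite sum $\sum d_k$ with $d_k=z_k\varphi_k(z_1,\dots,z_{k-1})$. For $p\in\{1,2\}$, let $a_p(Y)$ be the least constant such that
$$\Big\|\sum\varepsilon_kd_k\Big\|_p\le a_p(Y)\Big\|\sum d_k\Big\|_p\tag{1}$$
for all analytic martingales and all signs $\varepsilon_k$. By convexity, (1) then holds for $\varepsilon_k\in[-1,1]$. Put $a(Y)=a_2(Y)$. The space is AUMD if $a(Y)<\infty$, which is equivalent to $a_1(Y)<\infty$ by [G1].

The constant $\beta(Y)$ is defined like $a_2(Y)$, with arbitrary martingale differences. We use three standard facts from [HNVW, Chapter 4]: Paley–Walsh martingales suffice to compute $\beta(Y)$, UMD spaces are reflexive, and $\beta(Y)=\beta(Y^*)$.

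By (1), unimodular multipliers have norm at most $2a_p(Y)$ on analytic martingales. Averaging over them gives the first inequality below:
$$\Big\|\sum z_k\varphi_k\Big\|_p\le 2a_p(Y)\Big\|\sum w_k\varphi_k\Big\|_p,\qquad \Big\|\sum r_k\varphi_k\Big\|_p\le \pi a_p(Y)\Big\|\sum w_k\varphi_k\Big\|_p.\tag{2}$$
In the second, $r_k=\operatorname{sgn}\operatorname{Re}z_k$ and $\varphi_k$ depends only on $r_1,\dots,r_{k-1}$. It follows from the first because $\mathbb E(z_k\mid r_k)=2r_k/\pi$.

Let $P$ be the set of non-zero multi-indices whose last non-zero coordinate is positive. A *Hardy polynomial* is a trigonometric polynomial on $\mathbb T^N$ with spectrum in $P$.

For a finite random sequence $\xi=(\xi_k)$ in $Y$, independent of $(w_k)$, put $R(\xi)=\mathbb E\|\sum w_k\xi_k\|$. Let $u(Y)$ be the least constant such that
$$\Big\|\sum d_k\Big\|_1\le u(Y)\,R(d)$$
for all martingale difference sequences on finite probability spaces. The space is $\mathrm{UMD}^-$ if $u(Y)<\infty$. Using random signs, or other finite exponents, gives the same class; see [G2].

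Following [K1], $Y$ is *$H^1$-projective* if $H^1\hat\otimes Y$ coincides with $\widetilde H^1(Y)$, the closure of the analytic polynomials in $L^1(\mathbb T;Y)$. We need two results of Kouba.

- **(K-a)** [K2, Theorem 3.4]. If $Y$ is $H^1$-projective, then $a_1(Y)<\infty$.
- **(K-b)** [K2, Proposition 2.5]. Let $\mathcal L_N(X)$ be the space of operators $H^1\to X$ that vanish on $\zeta^n$ for $n>N$. Suppose that every $T\in\bigcup_N\mathcal L_N(X)$ extends to an operator $L^1\to X$ of norm at most $C\|T\|$. Then $X^*$ is $H^1$-projective. (In [K2] the extension is required to have finite spectrum. A de la Vallée-Poussin kernel achieves this.)

Let $B=(B^1,B^2,B^3)=(Z,W,W')$ be a Brownian motion in $\mathbb C^3$ with $\mathbb E|B^j_t|^2=t$. By Itô's representation theorem, each $f\in L^2\otimes Y$ can be written uniquely as
$$f=\mathbb Ef+\sum_j\int\partial_jf\,dB^j+\sum_j\int\bar\partial_jf\,d\overline{B^j}.$$
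All our integrands are predictable and square integrable, and have finite-dimensional range. We also write $\partial_Z,\partial_W,\partial_{W'}$ for $\partial_1,\partial_2,\partial_3$.

We call $f$ *holomorphic* (cf. [V]) if $\mathbb Ef=0$ and every $\bar\partial_jf$ vanishes. Let $\mathcal H$ be the space of scalar holomorphic functions of $(Z,W)$, and $\mathcal H_W$ the subspace of those depending on $W$ alone. For the bilinear pairing, the annihilator of $\mathcal H$ among functions of $(Z,W)$ is $\mathcal H+\mathbb C$.

The AUMD property was introduced by Garling [G1]. It fails in the trace class [HP] and in some superreflexive lattices [Q]. The spaces of Pisier [P1] and Kouba [K1] show that assumptions on both $X$ and $X^*$, such as cotype 2, need not even give non-trivial type. A recent preprint [O] shows that finite cotype of both spaces does give non-trivial type under the approximation property. It is also classical that $X$ is UMD when $X$ and $X^*$ both satisfy $\mathrm{UMD}^+$, the reverse of the $\mathrm{UMD}^-$ inequality in $L^2$ [G2]. That is a formal duality, and its hypothesis already excludes $\ell^1$ on each side. To our knowledge, the corresponding questions for AUMD and $\mathrm{UMD}^-$, both of which $\ell^1$ satisfies, had not been decided. This Note decides both.

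## 2. Theorems

We begin by transferring (1) to Brownian motion in the usual way.

**Proposition 1.** *Let $Y$ be AUMD and $p\in\{1,2\}$.*

1. *If $g\in L^2\otimes Y$ is holomorphic and $\varepsilon:\mathbb R_+\to[-1,1]$ is a step function, then for all $i,j$,*
$$\Big\|\int\varepsilon\,\partial_ig\,dB^j\Big\|_p\le a_p(Y)\|g\|_p.$$
2. *Inequality (1) holds for the martingale differences of Hardy polynomials, and hence of their limits.*

*Proof.* 1. For a $3\times3$ matrix $M$, put $T_Mg=\sum_{i,j}M_{ji}\int\varepsilon\,\partial_ig\,dB^j$. First let $M$ be diagonal with entries in $[-1,1]$. By Itô's isometry we may assume that
$$g=\sum_{k,i}\varphi_{k,i}\,(B^i_{t_k}-B^i_{t_{k-1}}),$$
with $\varphi_{k,i}$ known at time $t_{k-1}$ and $\varepsilon$ constant between the $t_k$.

The arguments of these increments are independent and uniform. They are also independent of the moduli and of the Brownian bridges between the $t_k$. Fix the moduli and the bridges, and order the pairs $(k,i)$ lexicographically. Then $g$ is an analytic martingale, and (1) gives $\|T_Mg\|_p\le a_p(Y)\|g\|_p$.

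A unitary image of $B$ is a Brownian motion with the same filtration. So the bound holds for every Hermitian contraction $M$. Finally, a matrix unit is either Hermitian or equal to $(M_1+iM_2)/2$ with $M_1,M_2$ Hermitian contractions.

2. On $[k-1,k)$, stop the martingale $M^k_t=\int_{k-1}^t(k-s)^{-1/2}dZ_s$ when it reaches $\mathbb T$. This happens almost surely. The exit points $z_k$ are independent and uniform, and $z_k^n=\int n(M^k)^{n-1}dM^k$ for $n\ge1$. A Hardy polynomial in the $z_k$ is therefore holomorphic, and its $k$-th difference is the part of its integral over $[k-1,k]$. Now apply 1. ∎

The next statement is the key step. It is in the spirit of Bourgain's lower estimate for dyadic martingales perturbed by scalar Hardy martingales [B1]. Its proof uses only Proposition 1 and the rotation invariance of Gaussian measure.

**Theorem 2.** *Let $Y$ be AUMD and $a=a(Y)$. Let $\eta$ be a $Y$-valued integrand that is predictable for the filtration of $Z$ alone. Let $h\in\mathcal H\otimes Y$ and $G=\int\eta\,d\overline W+h$. Then*
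$$\Big\|\int\eta\,dZ\Big\|_2\le 8a^2\|G\|_2.\tag{3}$$
*If $\eta$ is deterministic and $h\in\mathcal H_W\otimes Y$, then*
$$\Big\|\int\eta\,d\overline W\Big\|_2\le 8a\|G\|_2.\tag{4}$$

*Proof.* Write $h=\int\psi\,dW+\int\chi\,dZ$. Replace $G$ by the average of $\lambda G(Z,\lambda W)$ over $\lambda\in\mathbb T$. This keeps $\eta$ and does not increase the norm. It replaces $\psi$ by the average of $\lambda^2\psi(Z,\lambda W)$. We may therefore assume that
$$\mathbb E(\psi\mid Z)=0.\tag{5}$$

Put $V=(W+W')/\sqrt2$ and
$$A=G(Z,W)+G(Z,W')-\sqrt2\,G(Z,V).$$
The three pairs have the same law, so $\|A\|_2\le(2+\sqrt2)\|G\|_2$. Since $\eta$ depends only on $Z$, the three anti-holomorphic integrals cancel. Thus $A$ is holomorphic, with
$$\partial_WA=\psi(Z,W)-\psi(Z,V),\qquad\partial_{W'}A=\psi(Z,W')-\psi(Z,V).$$
Applying Proposition 1 to each of these and subtracting gives
$$\Big\|\int\big(\psi(Z,W)-\psi(Z,W')\big)\,dW\Big\|_2\le2a\|A\|_2\le7a\|G\|_2.$$
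Integrate out $W'$. By (5) we obtain $\|\int\psi\,dW\|_2\le7a\|G\|_2$. Hence
$$G_1=G-\int\psi\,dW=\int\eta\,d\overline W+\int\chi\,dZ$$
satisfies $\|G_1\|_2\le8a\|G\|_2$.

In the situation of (4) we have $\chi=0$, so (4) is proved. In general, $G_1$ is holomorphic with respect to the Brownian motion $(Z,\overline W,W')$. Proposition 1 for this motion gives $\|\int\eta\,dZ\|_2\le a\|G_1\|_2$, which is (3). ∎

We cannot dualize on Wiener space before we know that $X$ is UMD. On the torus, Fejér kernels remove the difficulty.

**Lemma.** *Let $\Phi$ be an $X^*$-valued trigonometric polynomial of mean zero on $\mathbb T^N$. Then*
$$\inf_h\|\Phi+h\|_2\le2\sup_g|\mathbb E\langle g,\Phi\rangle|,$$
*where $h$ runs over the $X^*$-valued Hardy polynomials and $g$ over the $X$-valued Hardy polynomials with $\|g\|_2\le1$.*

*Proof.* Let $s$ be the supremum. On the span of the constants and the Hardy polynomials, $\Phi$ defines a functional of norm at most $2s$. Extend it to $L^2(\mathbb T^N;X)$ and convolve with the Fejér kernel $\kappa_m$. The result is an $X^*$-valued polynomial $\Lambda_m$ with $\|\Lambda_m\|_2\le2s$. The polynomial $\Lambda_m-\kappa_m*\Phi$ has no spectrum in $-P\cup\{0\}$, so it is a Hardy polynomial. Let $m\to\infty$. ∎

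Until the end of the proof of Theorem 4, we write $a=a(X)$ and $a^*=a(X^*)$.

**Proposition 3.** *If $X$ and $X^*$ are AUMD, then the projections*
$$F\mapsto\sum_{k\le n}w_k\,\mathbb E(\bar w_kF),\qquad F\mapsto\sum_{k\le n}\bar w_k\,\mathbb E(w_kF)$$
*have norm at most $K=21aa^*$ on $L^2(\mathbb T^n;X)$ and on $L^2(\mathbb T^n;X^*)$.*

*Proof.* Put $\gamma_k=W_k-W_{k-1}$ and fix $y_1,\dots,y_n\in X^*$. Given $m$, let $\tau_0=0$, and let $\tau_j$ be the first time after $\tau_{j-1}$ at which $|W_t-W_{\tau_{j-1}}|=m^{-1/2}$. The variables $\zeta_j=m^{1/2}(W_{\tau_j}-W_{\tau_{j-1}})$ are independent and uniform on $\mathbb T$. By Itô's formula, scalar Hardy polynomials in the $\zeta_j$ belong to $\mathcal H_W$.

The variables $m(\tau_j-\tau_{j-1})$ are independent, with mean 1 and a common law that does not depend on $m$. Hence
$$\mathbb E|W_{\tau_{km}}-W_k|^2=\mathbb E|\tau_{km}-k|\to0.$$
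So $s_k=W_{\tau_{km}}-W_{\tau_{(k-1)m}}$, which is linear in the $\zeta_j$, tends to $\gamma_k$ in $L^2$. Apply the Lemma to $\sum\bar s_ky_k$, use (4) in $X^*$, and let $m\to\infty$. This gives
$$\Big\|\sum\bar\gamma_ky_k\Big\|_2\le16a^*\sup_g\Big|\sum\langle x_k,y_k\rangle\Big|,\qquad x_k=\mathbb E(\bar\gamma_kg),$$
where $g$ runs over the unit ball of $\mathcal H_W\otimes X$.

Now $x_k=\mathbb E\int_{k-1}^k\partial_Wg\,dt$. Therefore $\sum(Z_k-Z_{k-1})x_k$ is a conditional expectation of $\int\partial_Wg\,dZ$, and Proposition 1 gives $\|\sum\gamma_kx_k\|_2\le a$. For $F\in L^2(X^*)$ and $y_k=\mathbb E(\gamma_kF)$ we have $\sum\langle x_k,y_k\rangle=\mathbb E\langle\sum\gamma_kx_k,F\rangle$. Consequently
$$\Big\|\sum\bar\gamma_k\,\mathbb E(\gamma_kF)\Big\|_2\le16aa^*\|F\|_2.$$

Take $F$ to be a function of the $w_k=\gamma_k/|\gamma_k|$, and condition on these variables. Since $\mathbb E|\gamma_k|=\sqrt\pi/2$, the second projection has norm at most $64aa^*/\pi\le K$ on $L^2(X^*)$. The other three bounds follow by the substitution $w\mapsto\bar w$ and by transposition. ∎

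**Theorem 4.** *$X$ is UMD if and only if $X$ and $X^*$ are AUMD, and*
$$\max(a,a^*)\le\beta(X)\le32\min(a,a^*)^2\max(a,a^*).$$

*Proof.* The left inequality follows from $\beta(X)=\beta(X^*)$. Assume now that $a$ and $a^*$ are finite.

*Step 1: $X^*$ is UMD.* Order the variables as $w_1,z_1,\dots,w_n,z_n$. This interlacing comes from Bourgain's proof of Stein's inequality; its analytic form appears in [Q, §4]. Let $\eta_k(z_1,\dots,z_{k-1})$ be $X^*$-valued, and put $\Phi=\sum\bar w_k\eta_k$. We claim that
$$\|\Phi\|_2\le2K^2aa^*\sup\Big\{\Big|\sum\mathbb E\langle\varphi_k,\eta_k\rangle\Big|:\ \Big\|\sum w_k\varphi_k\Big\|_2\le1\Big\},\tag{6}$$
where the $\varphi_k(z_1,\dots,z_{k-1})$ are $X$-valued. By density we may assume that the $\eta_k$ are trigonometric polynomials.

Let $h$ be an $X^*$-valued Hardy polynomial. For fixed $z$, project $\Phi+h$ onto the span of the $\bar w_k$. The result is $\sum\bar w_k(\eta_k+h_k(z))$, and it has norm at most $K\|\Phi+h\|_2$. A monomial $\bar w_kz^\alpha$ can occur in $h$ only if $\alpha\ne0$ and the last non-zero coordinate of $\alpha$ is positive and has index at least $k$. So the result is a Hardy polynomial in $\bar w_1,z_1,\dots,\bar w_n,z_n$, and $\Phi$ is the sum of its differences at the steps $\bar w_k$. By Proposition 1,
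$$\|\Phi\|_2\le Ka^*\|\Phi+h\|_2.$$

Next let $g$ be an $X$-valued Hardy polynomial with $\|g\|_2\le1$. Its projection onto the span of the $w_k$ is a Hardy polynomial of norm at most $K$. The differences of this projection at the steps $w_k$ have the form $w_k\varphi_k(z_1,\dots,z_{k-1})$. They satisfy
$$\Big\|\sum w_k\varphi_k\Big\|_2\le Ka,\qquad\mathbb E\langle g,\Phi\rangle=\sum\mathbb E\langle\varphi_k,\eta_k\rangle.$$
The Lemma now yields (6).

Let $f=\sum r_k\eta_k$ be a Paley–Walsh martingale in $X^*$, with $r_k=\operatorname{sgn}\operatorname{Re}z_k$. Then
$$\sum\mathbb E\langle\varphi_k,\eta_k\rangle=\frac\pi2\,\mathbb E\Big\langle\sum z_k\varphi_k,f\Big\rangle.$$
By (2) in $X$, the supremum in (6) is at most $\pi a\|f\|_2$. By (2) in $X^*$, every transform of $f$ by signs has norm at most $\pi a^*\|\Phi\|_2$. Hence $X^*$ is UMD, and so is $X$.

*Step 2: the estimate.* We now know that $X$ is reflexive. Moreover, the orthogonal projection $Q$ of $L^2(Z,W)$ onto $\mathcal H$ extends boundedly to $X$-valued functions. Indeed, in terms of the four real coordinates of $(Z,W)$, it removes the mean and multiplies the vector of integrands by a constant matrix. In a UMD space, real symmetric matrices act boundedly, by the diagonalization used in Proposition 1. These matrices generate the algebra $M_4(\mathbb C)$.

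Realize a Paley–Walsh martingale $f$ in $X^*$ by means of the signs of $\operatorname{Re}(Z_k-Z_{k-1})$. Then
$$f=2\int\eta\,d\operatorname{Re}Z=\int\eta\,dZ+\int\eta\,d\overline Z,$$
with $\eta$ predictable for $\operatorname{Re}Z$. Given signs $\varepsilon_k$, let $\varepsilon=\varepsilon_k$ on $(k-1,k]$. The transform $f^\varepsilon$ is the conditional expectation of $2\int\varepsilon\eta\,dZ$ given $\operatorname{Re}Z$. By (3),
$$\|f^\varepsilon\|_2\le16(a^*)^2\delta,$$
where $\delta$ is the distance from $\Phi=\int\varepsilon\eta\,d\overline W$ to $\mathcal H\otimes X^*$.

By Hahn–Banach there is $g_0\in L^2(Z,W;X)$ with $\|g_0\|_2\le1$ that annihilates $\mathcal H\otimes X^*$ and satisfies $\mathbb E\langle g_0,\Phi\rangle=\delta$. Testing against functionals shows that $g_0-\mathbb Eg_0$ is fixed by $Q$. It therefore lies in the closure of $\mathcal H\otimes X$, and its norm is at most 2. For $g\in\mathcal H\otimes X$ we have
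$$\mathbb E\langle g,\Phi\rangle=\mathbb E\int\varepsilon\langle\partial_Wg,\eta\rangle\,dt=\mathbb E\Big\langle\int\varepsilon\,\partial_Wg\,dZ,\ f\Big\rangle.$$
By Proposition 1, this has modulus at most $a\|g\|_2\|f\|_2$. Thus $\delta\le2a\|f\|_2$, and $\beta(X^*)\le32(a^*)^2a$. Exchanging the roles of $X$ and $X^*$ completes the proof. ∎

The theorem can be stated without mention of the dual.

**Corollary 5.** *$X$ is UMD if and only if every quotient of $L^2([0,1];X)$ is AUMD.*

*Proof.* The UMD property passes to $L^2(X)$ and to quotients, which gives one direction. For the converse, $X$ is AUMD because it is one of the quotients.

Replace $[0,1]$ by $\mathbb T^{\mathbb N}$. Let $N$ be the closed span of the monomials $z^nx$ with $n\notin P$, and let $q:L^2(X)\to Y=L^2(X)/N$ be the quotient map. For a polynomial $f$, the function $\zeta\mapsto q(f(\zeta\,\cdot))$ is a $Y$-valued Hardy polynomial of constant norm. Its transform by signs is $\zeta\mapsto q(f^\varepsilon(\zeta\,\cdot))$. Hence $\|qf^\varepsilon\|\le a(Y)\|f\|_2$.

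An $X^*$-valued polynomial $g$ with spectrum in $-P$ annihilates $N$. Therefore
$$|\mathbb E\langle f,g^\varepsilon\rangle|=|\mathbb E\langle f^\varepsilon,g\rangle|\le a(Y)\|f\|_2\|g\|_2.$$
Replacing $z$ by $\bar z$ gives $a(X^*)\le a(Y)$, and Theorem 4 applies. ∎

We turn to $\mathrm{UMD}^-$, and first check that it is a weakening of AUMD. For Paley–Walsh martingales this is (2). For general martingales we use an outer function of two-valued modulus, a device also used in [Q].

**Proposition 6.** *For every $Y$, we have $u(Y)\le8\pi\,a_1(Y)^3$.*

*Proof.* Assume that $a_1=a_1(Y)$ is finite. We may write $d_k=D_k(\omega_1,\dots,\omega_k)$, where the $\omega_j$ are independent and $D_k$ has mean zero in its last variable. Take independent copies $\omega_k^+,\omega_k^-$, independent of $z$, and realize $\omega_k$ as $\omega_k^{r_k}$, where $r_k=\operatorname{sgn}\operatorname{Re}z_k$.

Put $b_k^\pm=D_k(\omega_1,\dots,\omega_{k-1},\omega_k^\pm)$. Then $d_k=b_k^{r_k}$, while $b_k^{-r_k}$ has conditional mean zero given all the $\omega_j$. Once the $\omega_j^\pm$ are fixed, $b_k^\pm$ is a function of $r_1,\dots,r_{k-1}$. So (2) gives
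$$\Big\|\sum d_k\Big\|_1\le\Big\|\sum r_k(b_k^+-b_k^-)\Big\|_1\le\pi a_1\big(R(b^+)+R(b^-)\big).$$

Let $t=1/(2a_1)$. Let $\theta$ be the outer function of modulus 1 where $\operatorname{Re}z>0$ and $t^2$ elsewhere on $\mathbb T$, normalized so that $\theta(0)=t$. For fixed $\omega_j^\pm$, the sum $\sum w_k\theta(z_k)b_k^+$ is a limit of Hardy polynomials in $w_1,z_1,w_2,\dots$. Its difference at the step $w_k$ is $tw_kb_k^+$. Proposition 1 and the contraction principle give
$$tR(b^+)\le a_1\big(R(d)+t^2R(b^+)\big).$$
Hence $R(b^+)\le4a_1^2R(d)$, and the same holds for $b^-$. ∎

The counterexample rests on a lifting property of $L^1\to L^1/H^1$. Its proof uses the following known results, in which $C_0,C_1,C_2$ are absolute constants.

- **Bourgain's theorem** ([B2]; see [P2, Chapter 6]). Any $\xi_1,\dots,\xi_n\in L^1/H^1$ have liftings $F_k\in L^1$ with $\int_{\mathbb T}(\sum|F_k|^2)^{1/2}\le C_0R(\xi)$.
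- **The corona theorem** of [R], [T]. If $f_i\in H^\infty$ and $e^{-2}\le\sum|f_i|^2\le1$ in the disc, there are $g_i\in H^\infty$ with $\sum f_ig_i=1$ and $\sum|g_i|^2\le C_1^2$.
- **Lépingle's inequality** [L]. For scalar adapted sequences, $\mathbb E(\sum|\mathbb E_{k-1}y_k|^2)^{1/2}\le2\,\mathbb E(\sum|y_k|^2)^{1/2}$.
- **Davis's inequality** [D]. For scalar martingale differences, $\mathbb E|\sum x_k|\le C_2\,\mathbb E(\sum|x_k|^2)^{1/2}$.

**Proposition 7.** *There is an absolute constant $c$ with the following property. Every martingale difference sequence $(\xi_k)$ in $L^1/H^1$, on a finite probability space, lifts to a martingale difference sequence $(x_k)$ in $L^1$, for the same filtration, such that*
$$R(x)\le cR(\xi)\qquad\text{and}\qquad\Big\|\sum x_k\Big\|_1\le cR(\xi).$$

*Proof.* We may assume that $R(\xi)=1$ and that every point $\omega$ has positive mass. Bourgain's theorem, applied at each $\omega$, gives liftings $F_k(\omega)$, which need not be adapted. Define functions on $\Omega\times\mathbb T$ by
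$$v=1+\Big(\sum|F_k|^2\Big)^{1/2},\qquad v_k=(\mathbb E_kv^{1/2})^2,\qquad v^*=\max_kv_k.$$
Then $\mathbb E\int_{\mathbb T}v\le1+C_0$. Doob's inequality gives $\mathbb Ev^*\le4\,\mathbb Ev$ almost everywhere on $\mathbb T$.

Since $\log^+s\le\sqrt s$, we have $\mathbb E_k\log^+(v/v_k)\le1$. Let $\theta_k(\omega)$ be the outer function of modulus $\min(1,v_k/v)$. By Poisson's formula, $\mathbb E_k\log|\theta_k|\ge-1$ throughout the disc. Jensen's inequality then gives $e^{-2}\le\mathbb E_k|\theta_k|^2\le1$ there.

On each atom of the $k$-th $\sigma$-algebra, apply the corona theorem to the functions $p_\omega^{1/2}\theta_k(\omega)$, where $p_\omega$ is the conditional mass of $\omega$. We obtain $g_k(\omega)\in H^\infty$ with
$$\mathbb E_k(\theta_kg_k)=1,\qquad\mathbb E_k|g_k|^2\le C_1^2.$$
Put $y_k=\mathbb E_k(\theta_kg_kF_k)$. If $\omega$ and $\omega'$ lie in the same atom, then $F_k(\omega')-F_k(\omega)\in H^1$. Since $H^1$ is an $H^\infty$-module, $y_k(\omega)-F_k(\omega)\in H^1$. So $(y_k)$ is an adapted lifting of $(\xi_k)$.

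By Cauchy–Schwarz, $|y_k|^2\le C_1^2v_k^2\,\mathbb E_k(|F_k|^2/v^2)$. Hence, almost everywhere on $\mathbb T$,
$$\mathbb E\Big(\sum|y_k|^2\Big)^{1/2}\le C_1(\mathbb Ev^*)^{1/2}\Big(\mathbb E\sum v_k\frac{|F_k|^2}{v^2}\Big)^{1/2}\le C_1\mathbb Ev^*\le4C_1\mathbb Ev.$$
Since $\mathbb E_{k-1}\xi_k=0$, the differences $x_k=y_k-\mathbb E_{k-1}y_k$ also lift $\xi_k$. Lépingle's inequality gives
$$\mathbb E\int_{\mathbb T}\Big(\sum|x_k|^2\Big)^{1/2}\le12C_1(1+C_0).$$
The left side dominates $R(x)$. By Davis's inequality it also dominates $\|\sum x_k\|_1/C_2$. ∎

We feed this into Pisier's amalgamation procedure [P1]. The bookkeeping of constants follows [P1] and [K1, Théorème 3].

**Theorem 8.** *Every $\mathrm{UMD}^-$ space $E$ is isometric to a subspace of a space $X$ such that $u(X)\le\max(u(E),2c)$ and $X^*$ is $H^1$-projective. If $E$ is separable, $X$ can be taken separable.*

*Proof.* For each $N$, choose a dense subset of the unit ball of $\mathcal L_N(E)$, countable if $E$ is separable. Let $\Lambda$ be the union of these sets. Put $L=\ell^1(\Lambda;L^1)$, $H=\ell^1(\Lambda;H^1)$ and $t=1/(2+2c)$. Define $U:H\to E$ by $U((h_T))=t\sum_TTh_T$, and let
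$$E_1=(L\oplus_1E)/\{(h,-Uh):h\in H\}.$$
Write $[x,e]$ for the class of $(x,e)$. Since $\|U\|\le t\le1$, the map $e\mapsto[0,e]$ is isometric. Its range is the kernel of the natural contraction $q:E_1\to L/H$. Since $[h,0]=[0,Uh]$, each $T\in\Lambda$ extends to an operator $L^1\to E_1$ of norm at most $1/t$.

We estimate $u(E_1)$. Let $(d_k)$ be a martingale difference sequence in $E_1$. Proposition 7, applied coordinatewise in $L/H=\ell^1(\Lambda;L^1/H^1)$, lifts $(qd_k)$ to a martingale difference sequence $(x_k)$ in $L$. Then $d_k=[x_k,e_k]$ for a unique martingale difference sequence $(e_k)$ in $E$.

Given $\delta>0$, choose a simple $H$-valued function $h$ of $(\omega,w)$ such that
$$A_1=\mathbb E\Big\|\sum w_kx_k+h\Big\|,\qquad A_2=\mathbb E\Big\|\sum w_ke_k-Uh\Big\|$$
satisfy $A_1+A_2\le R(d)+\delta$. We have $R(qd)\le A_1$, so $R(x)$ and $\|\sum x_k\|_1$ are both at most $cA_1$. It follows that $\mathbb E\|h\|\le(1+c)A_1$, and hence $R(e)\le A_2+A_1/2$. Therefore
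$$\Big\|\sum d_k\Big\|_1\le cA_1+u(E)\Big(A_2+\frac{A_1}2\Big)\le\max(u(E),2c)\,(A_1+A_2).$$
Thus $u(E_1)\le\max(u(E),2c)$.

Iterate to obtain $E\subset E_1\subset E_2\subset\cdots$, and let $X$ be the completion of the union. The bound on $u$ passes to $X$ by density. The operators chosen at the successive stages are dense in the unit ball of each $\mathcal L_N(X)$. So every $T\in\mathcal L_N(X)$ is the sum of a series $\sum\lambda_iT_i$ of such operators, with $\sum|\lambda_i|\le2\|T\|$. It therefore extends to $L^1$ with norm at most $2\|T\|/t$. By (K-b), $X^*$ is $H^1$-projective. ∎

**Corollary 9.** *There is a separable space $X$ containing $\ell^1$, and hence not UMD, such that $X^*$ is AUMD and both $X$ and $X^*$ are $\mathrm{UMD}^-$.*

*Proof.* The space $\ell^1$ is $\mathrm{UMD}^-$ by the inequalities of Davis and Khintchine. Apply Theorem 8 to it, then (K-a) and Proposition 6. ∎

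*Remarks.*

– On any class of spaces where $a(X)$ is bounded, Theorem 4 shows that $\beta(X)$ and $a(X^*)$ are equivalent up to a constant. So the dependence on the larger constant is optimal. We do not know whether the square on the smaller one is needed.

– Blower [Bl] characterized AUMD by the boundedness of Hörmander–Mikhlin type multipliers on the vector-valued Hardy space. By Theorem 4, that multiplier theorem for $\widetilde H^1(X)$ and $\widetilde H^1(X^*)$, which concerns analytic functions only, implies that the Hilbert transform is bounded on all of $L^2(\mathbb T;X)$.

– Spaces with $\mathrm{UMD}^-$ have finite cotype [G2], so by [O] the space of Corollary 9 fails the approximation property. We leave open whether a space with the approximation property is UMD when it and its dual are $\mathrm{UMD}^-$.
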